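\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\noindent\underline{Proof of Claim.} }{\hfill$\diamondsuit$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\newcommand{\ess}{\spec_{\mathrm{ess}}}
\numberwithin{equation}{section}

\title{Generic Pure Point Spectrum on the Bethe Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

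\begin{document}

\begin{abstract}
We show that an arbitrarily small potential opens a spectral gap at any prescribed energy for any bounded Schr\"odinger operator on a tree of bounded degree. As a consequence, a generic bounded potential on the Bethe lattice has pure point spectrum, exponentially decaying eigenfunctions, and Cantor essential spectrum, and every bounded potential acquires pure point spectrum after a small perturbation that vanishes at infinity. The same holds on the Cayley graph of the modular group, where a suitable magnetic field instead produces an open set of potentials with absolutely continuous spectrum.
\end{abstract}

\maketitle

\section{Introduction}

We study the spectral type of Schr\"odinger operators with bounded potentials on trees. The basic example is the \emph{Bethe lattice} $\B$, the infinite regular tree of some fixed degree at least three, with the operators
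\begin{equation}\label{eq:bethe}
[H_V\psi](x)=\sum_{y\sim x}\psi(y)+V(x)\psi(x),\qquad \psi\in\ell^2(\B).
\end{equation}
This model is known for the stability of its extended states. Klein proved that absolutely continuous spectrum survives the addition of a weak i.i.d.\ potential \cite{Klein}; see \cite{ASW,AW,FHS,JL} for other proofs and extensions. It also survives suitable slowly decaying potentials \cite{Denisov}. On a class of non-regular trees of finite cone type, it survives every small potential with a certain radial symmetry \cite{KLW}.

On the line, Avila and Damanik recently proved that a generic element of $\ell^\infty(\Z)$ has pure point spectrum and Cantor essential spectrum \cite{AD}. Here and below, \emph{generic} refers to a dense $G_\delta$ set in the supremum norm. It is natural to ask which of the two phenomena prevails on the Bethe lattice. The method of \cite{AD} cannot decide this. Its first step is to localize a given operator by adding weak independent noise, and on $\B$ Klein's theorem rules out that step. Its second step steers finitely many transfer matrices along each of the two ends of $\Z$, whereas a tree requires simultaneous control along exponentially many branches. Radial potentials on $\B$ reduce to the half-line, but they form a nowhere dense set.

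We show that localization prevails. The main step is to open a gap at one energy in an arbitrary bounded background. To do so, we follow the whole set of values that small perturbations can give to the Weyl function of a subtree, and we assign a size to this set. The Borell--Brascamp--Lieb inequality shows that merging subtrees does not reduce this size, however many there are and however much they differ. A separate argument, valid on every graph of bounded degree, converts the ability to open gaps into pure point spectrum.

\begin{theorem}\label{t:generic}
For generic bounded $V:\B\to\R$, the operator $H_V$ has an orthonormal basis of eigenfunctions whose eigenvalues are isolated and of finite multiplicity. Each eigenfunction $\psi$ satisfies
\begin{equation}\label{eq:decay}
\sum_x e^{2\alpha|x|}|\psi(x)|^2<\infty\quad\text{for some }\alpha=\alpha(\psi)>0,
\end{equation}
where $|x|$ is the distance from $x$ to a fixed vertex. Moreover, $\ess H_V$ is a Cantor set.
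\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(a)] Such potentials occur arbitrarily close to zero and arbitrarily close to every realization of a bounded Anderson model. As far as we know, this is the first proof that pure point spectrum is generic on a graph where weak random potentials preserve absolutely continuous spectrum.

\item[(b)] The theorem holds on every infinite tree of bounded degree. The case of $\Z$ is the theorem of \cite{AD}; our proof uses no results on random operators. For the trees of \cite{KLW}, the theorem shows that stability under small potentials fails once the symmetry assumption is dropped.

\item[(c)] The topology matters. In the topology of pointwise convergence, genericity arguments typically lead to singular continuous spectrum \cite{Simon}.

\item[(d)] We do not determine the Lebesgue measure of the generic spectrum. Nor does our way of opening gaps apply to $\Z^2$, or to the product of a tree with a finite graph.
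\end{enumerate}
\end{remark}

The Weyl--von Neumann theorem says that every self-adjoint operator has a small compact perturbation with pure point spectrum. On a tree, that perturbation can be taken to be a potential.

\begin{theorem}\label{t:wvn}
For every bounded $V:\B\to\R$ and every $\eps>0$, there is $W:\B\to\R$ with $\|W\|_\infty<\eps$ and $\lim_{|x|\to\infty}W(x)=0$ such that $H_{V+W}$ has pure point spectrum.
\end{theorem}

Both theorems extend to the Cayley graphs of free products of finite groups, with the generating sets described below. However, large-scale resemblance to a tree is not enough. Both conclusions fail for a magnetic operator on one of these graphs; see Section~\ref{ss:magnetic}.

Section~\ref{s:results} states the general results and derives Theorems~\ref{t:generic} and~\ref{t:wvn} from them. Section~\ref{s:gaps} proves the gap-opening theorem. Section~\ref{s:point} deduces pure point spectrum from it and then treats the magnetic example.

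\section{General Setting and Results}\label{s:results}

\subsection{Framework: Operators on Graphs}
Throughout, $X$ is the vertex set of an infinite connected graph of bounded degree, and $B_r=\{x:|x|\le r\}$. We fix a bounded self-adjoint operator $J$ on $\ell^2(X)$ whose entries $J_{xy}$ vanish unless $x$ and $y$ are equal or adjacent. A \emph{potential} is an element of $\ell^\infty(X,\R)$, and
\[
H_V=J+V.
\]
We write $1_F$ for the indicator function of $F\subseteq X$, and $\chi_S(H_V)$ for the spectral projection onto $S\subseteq\R$.

\begin{definition}
The operator $J$ is \emph{uniformly gap-rich} if for every $\eps>0$ there is $\delta>0$ with the following property. For every potential $V$ and every $E\in\R$, there is a potential $W$ such that
\[
\|W\|_\infty\le\eps\quad\text{and}\quad\dist(E,\spec H_{V+W})\ge\delta.
\]
\end{definition}

The term \emph{gap-rich} comes from Fillman, Gradner, and Hendricks \cite{FGH}, who use it for a related property of periodic one-dimensional models. The definition involves one energy at a time, yet it determines the generic spectral type.

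\begin{theorem}\label{t:criterion}
If $J$ is uniformly gap-rich, then the conclusions of Theorem~\ref{t:generic} hold for $H_V=J+V$ and generic $V\in\ell^\infty(X,\R)$.
\end{theorem}

\begin{theorem}\label{t:criterionwvn}
If $J$ is uniformly gap-rich, then for every potential $V$ and $\eps>0$ there is a potential $W$ vanishing at infinity, with $\|W\|_\infty<\eps$, such that $H_{V+W}$ has pure point spectrum.
\end{theorem}

\subsection{Arboreal Operators}

\begin{definition}\label{d:arboreal}
We call $J$ \emph{arboreal} with constant $\kappa>0$ if
\begin{equation}\label{eq:arboreal}
J=D+\sum_{b}\sigma_b\,v_bv_b^*,
\end{equation}
where $D$ is a potential, $\sigma_b=\pm1$, and the $v_b$ are finitely supported vectors such that:
\begin{enumerate}
\item[(i)] the bipartite graph joining $x$ to $b$ whenever $v_b(x)\ne0$ is locally finite and has no cycles;
\item[(ii)] $\sum_x|v_b(x)|^2\le\kappa$ for each $b$, and $\sum_b|v_b(x)|^2\le\kappa$ for each $x$.
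\end{enumerate}
\end{definition}

The next theorem is the heart of the paper. Its bound is independent of both the background potential and the energy.

\begin{theorem}\label{t:gap}
Let $J$ be arboreal with constant $\kappa$, and let $0<\eps\le\kappa$. For every potential $V$ and $E\in\R$, there is a potential $W$ with $\|W\|_\infty\le\eps$ and
\[
\dist(E,\spec H_{V+W})\ge10^{-14}\,\kappa\,(\eps/\kappa)^{15}.
\]
In particular, $J$ is uniformly gap-rich.
\end{theorem}

The constants are not optimized. To describe the examples, recall that a \emph{block} of a graph is a maximal connected subgraph with no cut vertex of its own.

\begin{proposition}\label{p:examples}
The operator $J$ is arboreal if $X$ is a tree. It is also arboreal if every block of $X$ is a complete graph and $J$ is the adjacency operator.
\end{proposition}

\begin{proof}
On a tree, use one vector for each edge $b=\{x,y\}$ with $J_{xy}\ne0$, namely
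\[
v_b=|J_{xy}|^{1/2}\delta_x+\overline{J_{xy}}\,|J_{xy}|^{-1/2}\delta_y.
\]
In the second case, use the indicator function of each block; the incidence graph of vertices and blocks is a tree. In both cases, take $\sigma_b=1$ and let $D$ correct the diagonal. Condition (ii) holds for some $\kappa$ because the degrees are bounded.
\end{proof}

The second case includes line graphs of trees. It also includes the Cayley graph of a free product of finitely many finite groups, generated by all nontrivial elements of the factors.

\begin{proof}[Proof of Theorems~\ref{t:generic} and~\ref{t:wvn}]
The adjacency operator of $\B$ is uniformly gap-rich by Proposition~\ref{p:examples} and Theorem~\ref{t:gap}. Apply Theorems~\ref{t:criterion} and~\ref{t:criterionwvn}.
\end{proof}

\subsection{Magnetic Operators}\label{ss:magnetic}
Let $X=\mathrm{PSL}(2,\Z)=\langle a,b\mid a^2=b^3=1\rangle$. Its Cayley graph is the $3$-regular tree with every vertex replaced by a triangle. Put
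\[
[J_\varphi\psi](x)=\psi(xa)+e^{i\varphi}\psi(xb)+e^{-i\varphi}\psi(xb^{-1}).
\]
The results above apply to $J_0$. A magnetic flux through the triangles changes the answer.

\begin{theorem}\label{t:magnetic}
There is $\eps_0>0$ such that, for every potential with $\|V\|_\infty\le\eps_0$, the spectrum of $J_{\pi/2}+V$ contains $(-\eps_0,\eps_0)$ and is purely absolutely continuous there.
\end{theorem}

\section{Opening a Gap}\label{s:gaps}

We prove Theorem~\ref{t:gap} for finite matrices and then pass to the limit. The analytic input is the one-dimensional Borell--Brascamp--Lieb inequality at the endpoint exponent $-1$ \cite{Borell,BL}. We include its standard proof by monotone transport; compare \cite{Gardner}.

\begin{lemma}\label{l:bbl}
Let $F_1,\dots,F_n,h:\R\to[0,\infty)$ be bounded Borel functions with compact support. Suppose that
\[
h(t_1+\dots+t_n)\ge\Big(\sum_{j=1}^n\frac1{F_j(t_j)}\Big)^{-1}
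\]
whenever all the $F_j(t_j)$ are positive. Then $\int h\ge\min_j\int F_j$.
\end{lemma}

\begin{proof}
We may assume that $c=\min_j\int F_j>0$. For $0<u<c$, let $\tau_j(u)$ be the least $t$ with $\int_{-\infty}^tF_j=u$. Then $\tau_j$ is strictly increasing and pushes Lebesgue measure on $(0,c)$ to a restriction of $F_j(t)\,dt$. Hence, for almost every $u$, the point $\tau_j(u)$ is a Lebesgue point of $F_j$ and $\tau_j'(u)$ exists. Differentiating the defining identity gives $F_j(\tau_j(u))\tau_j'(u)=1$. The function $\tau=\sum_j\tau_j$ is strictly increasing, and the hypothesis gives $h(\tau(u))\tau'(u)\ge1$ almost everywhere. Therefore
\[
\int h\ge\int_0^c h(\tau(u))\tau'(u)\,du\ge c.\qedhere
\]
\end{proof}

\subsection{The Recursion on a Finite Tree}
Consider a finite matrix $A$ of the form \eqref{eq:arboreal} with $\kappa=1$. Assume that every $v_b$ has at least two nonzero entries and that the bipartite graph $T$ in Definition~\ref{d:arboreal} is connected. Thus $T$ is a finite tree. We call its nodes $x$ \emph{active} and its nodes $b$ \emph{passive}, and we root it at an active node. The two types alternate along every path, and each passive node has a child.

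Write $C(p)$ for the set of children of $p$, and $T_p$ for the subtree consisting of $p$ and its descendants. If the edge from a node $q$ to its parent is $\{x,b\}$, put $w_q=|v_b(x)|^2>0$. Then
\begin{equation}\label{eq:weights}
\sum_{q\in C(p)}w_q\le1.
\end{equation}
Set $e_x=1$ and $c_x=-D(x)$ at active nodes, and $e_b=0$ and $c_b=\sigma_b$ at passive nodes. Given a potential $W$, extended by zero to the passive nodes, define from the leaves upward
\begin{equation}\label{eq:recursion}
s_p(E)=c_p+e_pE-W(p)+\sum_{q\in C(p)}w_qg_q(E),\qquad g_p(E)=-\frac1{s_p(E)},
\end{equation}
for as long as no division by zero occurs. This is the usual recursion for Weyl functions on a tree.

\begin{lemma}\label{l:det}
If \eqref{eq:recursion} is defined at $E$ for all $p\in T$, then $E\notin\spec(A+W)$.
\end{lemma}

\begin{proof}
Let $\widehat A$ be the matrix indexed by $T$ with
\[
\widehat A_{xx}=D(x)+W(x)-E,\qquad\widehat A_{bb}=-\sigma_b,\qquad\widehat A_{xb}=\overline{\widehat A_{bx}}=v_b(x),
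\]
and all other entries zero. Gaussian elimination from the leaves upward has pivots $-s_p(E)$, so $\widehat A$ is invertible. The Schur complement obtained by eliminating all the passive nodes is $A+W-E$, which is therefore invertible too.
\end{proof}

We will open a gap at $E=0$. Abbreviate $s_p=s_p(0)$ and $g_p=g_p(0)$, and put $M_p=s_p'(0)$ and $m_p=g_p'(0)$. These derivatives are positive and satisfy
\begin{equation}\label{eq:mass}
M_p=e_p+\sum_{q\in C(p)}w_qm_q,\qquad m_p=g_p^2M_p.
\end{equation}
Let $z_p=0$ if $p$ is active and $z_p=-c_p$ if $p$ is passive. Whenever $g_p$ is defined,
\begin{equation}\label{eq:lower}
m_p\ge(g_p-z_p)^2.
\end{equation}
For active $p$, this follows from $M_p\ge1$. If $p$ is passive, its children are active, so \eqref{eq:weights} and the Cauchy--Schwarz inequality give
\[
M_p\ge\sum_qw_qg_q^2\ge\Big(\sum_qw_qg_q\Big)^2=(s_p-c_p)^2.
\]
Multiplying by $g_p^2$ and using $c_p=\pm1$ yields \eqref{eq:lower}.

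To obtain a gap, it is enough to bound all the derivatives $m_p$.

\begin{lemma}\label{l:masstogap}
Suppose that \eqref{eq:recursion} is defined at $E=0$ and that $m_p\le\Lambda$ for every $p\in T$. Then $A+W$ has no eigenvalue $E$ with $|E|\le\frac1{24}(1+\Lambda)^{-5/2}$.
\end{lemma}

\begin{proof}
Put $N=1+\Lambda$ and $\theta=1/(4N)$. By \eqref{eq:weights}, \eqref{eq:mass}, and \eqref{eq:lower}, we have $M_p\le N$ and $|g_p|\le1+\sqrt\Lambda\le2\sqrt N$. Fix $E$ in the stated range. We show by induction from the leaves that $g_p(E)$ is defined and that
\begin{equation}\label{eq:stable}
|g_p(E)-g_p|\le
\begin{cases}
2|E|m_p&\text{if $p$ is active},\\
2(1-\theta)^{-1}|E|m_p&\text{if $p$ is passive}.
\end{cases}
\end{equation}
Assume this for the children of $p$, and let $d=s_p(E)-s_p$. If $p$ is passive, then $|d|\le2|E|M_p$. If $p$ is active, then
\[
|d|\le|E|+\frac{2(M_p-1)}{1-\theta}|E|\le\frac{2M_p-1}{1-\theta}|E|.
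\]
In both cases $|d|\le3N|E|$, so $|g_pd|\le6N^{3/2}|E|\le\theta$. Hence $s_p(E)\ne0$ and
\[
|g_p(E)-g_p|=\frac{g_p^2|d|}{|1-g_pd|}\le\frac{g_p^2|d|}{1-\theta}.
\]
This is \eqref{eq:stable} for passive $p$. For active $p$, use in addition
\[
(1-\theta)^2\ge1-\frac1{2N}\ge\frac{2M_p-1}{2M_p}.
\]
Lemma~\ref{l:det} completes the proof.
\end{proof}

\subsection{Choosing the Potential}

\begin{proposition}\label{p:choice}
Let $0<\eps\le1$ and $\Lambda=(320/\eps^3)^2$. There is $W$ with $\|W\|_\infty\le\eps$ such that \eqref{eq:recursion} is defined at $E=0$ and $m_p\le\Lambda$ for all $p\in T$.
\end{proposition}

\begin{proof}
Consider potentials on the active nodes of $T_p$ with values in $[-\eps,\eps]$. Let $\cA_p$ be the set of those for which $g_q$ is defined and $m_q\le\Lambda$ at every $q\in T_p$. Define $\cA_p'$ by imposing the same conditions only on $T_p\setminus\{p\}$. Then
\[
\cA_p'=\begin{cases}
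[-\eps,\eps]\times\prod_{q\in C(p)}\cA_q&\text{if $p$ is active},\\
\prod_{q\in C(p)}\cA_q&\text{if $p$ is passive},
\end{cases}
\]
and, since $M_p>0$,
\[
\cA_p=\{W\in\cA_p':M_p\le\Lambda s_p^2\}.
\]
By induction these sets are compact, $s_p$ and $M_p$ are continuous on $\cA_p'$, and $g_p$ and $m_p$ are continuous on $\cA_p$. With the convention $\max\emptyset=0$, define
\begin{align*}
\phi_p(s)&=\max\{1/M_p:W\in\cA_p',\ s_p=s\},\\
f_p(g)&=\max\{1/m_p:W\in\cA_p,\ g_p=g\}.
\end{align*}
These functions are bounded, compactly supported, and upper semicontinuous.

Put $\beta=4/\sqrt\Lambda=\eps^3/80$. We will prove by induction from the leaves that
\begin{equation}\label{eq:induction}
\int f_p\ge\eps+\beta\quad\text{for active }p,\qquad\int f_p\ge\eps\quad\text{for passive }p.
\end{equation}
At the root, this shows that $\cA_p$ is nonempty, as required. We first bound the cost of imposing $m_p\le\Lambda$.

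\begin{claim}\label{c:loss}
For every $p$, we have $\int f_p\ge\int\phi_p-\beta$.
\end{claim}

\begin{claimproof}
For $g\ne0$, let $\tilde f(g)=g^{-2}\phi_p(-1/g)$. A change of variables gives $\int\tilde f=\int\phi_p$. By \eqref{eq:mass}, $\tilde f(g)$ is the maximum of $1/m_p$ over those $W\in\cA_p'$ with $g_p=g$. Thus $f_p(g)=\tilde f(g)$ whenever $\tilde f(g)\ge1/\Lambda$. Also, $\tilde f(g)\le(g-z_p)^{-2}$ by \eqref{eq:lower}. It follows that
\[
\int(\tilde f-f_p)\le\int\min\{\Lambda^{-1},(g-z_p)^{-2}\}\,dg=\frac4{\sqrt\Lambda}=\beta.
\]
\end{claimproof}

For $q\in C(p)$, let $F_q(t)=w_q^{-1}f_q(t/w_q)$, so that $\int F_q=\int f_q$. If $F_q(t_q)>0$, then some element of $\cA_q$ satisfies
\begin{equation}\label{eq:select}
w_qg_q=t_q,\qquad w_qm_q=1/F_q(t_q).
\end{equation}
These choices can be made independently for different children, because their subtrees are disjoint.

\begin{claim}\label{c:passive}
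If $p$ is passive, then $\int\phi_p\ge\min_{q\in C(p)}\int f_q$.
\end{claim}

\begin{claimproof}
The choices \eqref{eq:select} give $s_p=c_p+\sum_qt_q$ and $M_p=\sum_q1/F_q(t_q)$. Apply Lemma~\ref{l:bbl} with $h(t)=\phi_p(c_p+t)$.
\end{claimproof}

At an active node, the freedom to choose $W(p)$ produces a definite gain.

\begin{claim}\label{c:active}
If $p$ is active and $\int f_q\ge\eps$ for all $q\in C(p)$, then $\int\phi_p\ge\eps+2\beta$.
\end{claim}

\begin{claimproof}
Define
\[
h(s)=\frac{\phi_p(s)}{1+\phi_p(s)}=\max\Big\{\frac1{M_p+1}:W\in\cA_p',\ s_p=s\Big\},
\]
and let $F_0=\frac12\,1_{[-\eps,\eps]}$, which has integral $\eps$. Make the choices \eqref{eq:select} and take $W(p)=-t_0$ with $|t_0|\le\eps$. Then
\[
s_p=c_p+t_0+\sum_qt_q,\qquad M_p+1=\frac1{F_0(t_0)}+\sum_q\frac1{F_q(t_q)}.
\]
Lemma~\ref{l:bbl} gives $\int h\ge\eps$. This includes the case in which $p$ has no children.

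Next, put $s^*=c_p+\sum_qw_qz_q$. By \eqref{eq:weights} and \eqref{eq:lower}, every $W\in\cA_p'$ satisfies
\[
M_p\ge\sum_qw_q(g_q-z_q)^2\ge\Big(\sum_qw_q(g_q-z_q)\Big)^2=(s_p-s^*+W(p))^2.
\]
Hence $h(s)\le(|s-s^*|-\eps)^{-2}$ when $|s-s^*|>\eps$. The integral of $h$ outside
\[
I=\{s:|s-s^*|\le\eps+4/\eps\}
\]
is therefore at most $\eps/2$, and so $\int_Ih\ge\eps/2$. Since $|I|\le10/\eps$, the Cauchy--Schwarz inequality gives $\int h^2\ge\eps^3/40=2\beta$. The claim now follows from $\phi_p=h/(1-h)\ge h+h^2$.
\end{claimproof}

Claims~\ref{c:loss} and~\ref{c:passive} give the inductive step in \eqref{eq:induction} at passive nodes. Claims~\ref{c:loss} and~\ref{c:active} give it at active nodes, including the leaves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
After rescaling and absorbing $V-E$ into $D$, we may assume that $\kappa=1$, $V=0$, and $E=0$. The restriction $J_r$ of $J$ to $\ell^2(B_r)$ has the form \eqref{eq:arboreal}, with the vectors $v_b$ restricted to $B_r$. Absorb into $D$ the terms whose vectors now have at most one nonzero entry. Then $J_r$ is a direct sum of matrices of the kind considered above. Proposition~\ref{p:choice} and Lemma~\ref{l:masstogap} provide $W_r:B_r\to[-\eps,\eps]$ such that
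\[
\|(J_r+W_r)u\|\ge\delta\|u\|\quad\text{for all }u\in\ell^2(B_r),
\]
where
\[
\delta=\frac{(1+\Lambda)^{-5/2}}{24}\ge\frac{\eps^{15}}{24\cdot321^5}\ge10^{-14}\eps^{15}.
\]
Along a subsequence, $W_r$ converges pointwise to a potential $W$ with $\|W\|_\infty\le\eps$. In the limit, $\|(J+W)u\|\ge\delta\|u\|$ for finitely supported $u$, and hence for all $u\in\ell^2(X)$.
\end{proof}

\section{From Gaps to Spectral Type}\label{s:point}

\subsection{Preserving Isolated Eigenvalues}
A \emph{discrete projection} of $H_V$ is a spectral projection $\chi_S(H_V)$, where $S$ is a finite, possibly empty, subset of $\spec H_V\setminus\ess H_V$. It has finite rank. By Weyl's criterion, $E\notin\ess H_V$ if and only if there are $c>0$ and a finite set $F\subseteq X$ such that
\begin{equation}\label{eq:weyl}
\|(H_V-E)u\|\ge c\|u\|\quad\text{whenever }1_Fu=0.
\end{equation}
The first lemma is a form of the eigenvalue stability principle of Vock and Hunziker \cite{VH}.

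\begin{lemma}\label{l:stability}
Let $U_k\to U$ pointwise, with $\sup_k\|U_k\|_\infty<\infty$. Suppose that every $H_{U_k}$ satisfies \eqref{eq:weyl} with the same $E$, $c$, and $F$. Let $I=[E-a,E+a]$, where $0<a<c$ and neither endpoint is an eigenvalue of $H_U$. Then $P_k=\chi_I(H_{U_k})$ and $P=\chi_I(H_U)$ are discrete projections, and $\|P_k-P\|\to0$.
\end{lemma}

\begin{proof}
Since $H_{U_k}\to H_U$ strongly, $H_U$ also satisfies \eqref{eq:weyl}. For each of these operators, the spectral subspace of $(E-c,E+c)$ contains no nonzero vector vanishing on $F$, so its dimension is at most $\#F$. Thus $P_k$ and $P$ are discrete.

The assumption on the endpoints gives $P_k\to P$ strongly. As $P$ has finite rank, $\|(1-P_k)P\|\to0$. Norm convergence follows once we know that $\rank P_k\le\rank P$ for large $k$. If this fails, then along a subsequence there are unit vectors $u_k$ with $P_ku_k=u_k$ and $Pu_k=0$. For each $x$,
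\[
|u_k(x)|=|\langle(P_k-P)\delta_x,u_k\rangle|\to0.
\]
Hence $1_Fu_k\to0$, and \eqref{eq:weyl} yields $\liminf\|(H_{U_k}-E)u_k\|\ge c$. This contradicts $\|(H_{U_k}-E)u_k\|\le a$.
\end{proof}

From now until Section~\ref{ss:magneticproof}, assume that $J$ is uniformly gap-rich. We can then open several gaps at once. For every $n$ and $\eta>0$, there is $\delta_n(\eta)>0$ such that any potential has a perturbation of norm at most $\eta$ which puts any $n$ prescribed energies at distance at least $\delta_n(\eta)$ from the spectrum. Indeed, to pass from $n$ to $n+1$, treat the first $n$ energies using a perturbation of norm at most $\eta/2$. Then treat the last one using a perturbation of norm at most $\frac12\min\{\eta,\delta_n(\eta/2)\}$.

This lets us replace a potential near infinity while keeping finitely many eigenspaces almost fixed.

\begin{lemma}\label{l:splice}
Let $U$ and $U'$ be potentials, let $P_1,\dots,P_n$ be discrete projections of $H_U$, and let $\eta>0$. There are potentials $Y_r$ and finite sets $F_r\supseteq B_r$, for $r\ge1$, such that:
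\begin{enumerate}
\item[(i)] $Y_r=U$ on $B_r$, $|Y_r-U|\le\eta$ on $F_r$, and $|Y_r-U'|\le\eta$ outside $F_r$;
\item[(ii)] $H_{Y_r}$ has discrete projections $P_{i,r}$ with $\|P_{i,r}-P_i\|\to0$ as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P_i=\chi_{S_i}(H_U)$ and $S=\bigcup_iS_i$. Choose $c>0$ and a finite set $F$ so that $H_U$ satisfies \eqref{eq:weyl}, with constant $2c$, for all $E\in S$. We may assume that $\eta\le c$.

Let $Z_\ell$ equal $U$ on $B_\ell$ and $U'$ elsewhere. There are $\delta>0$, independent of $\ell$, and potentials $W_\ell$ with $\|W_\ell\|_\infty\le\eta$ such that every $E\in S$ is at distance at least $\delta$ from $\spec H_{Z_\ell+W_\ell}$. Pass to a subsequence along which $W_\ell\to W$ pointwise, and put
\[
Y_{r,\ell}=Z_\ell+1_{X\setminus B_r}W_\ell,\qquad Y_{r,\infty}=U+1_{X\setminus B_r}W.
\]
Choose $0<a<\min\{c,\delta\}$ so that the intervals $I_E=[E-a,E+a]$, $E\in S$, are disjoint and satisfy $I_E\cap\spec H_U=\{E\}$. By avoiding countably many values of $a$, we can also ensure that their endpoints are not eigenvalues of any $H_{Y_{r,\infty}}$.

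On vectors vanishing on $B_r$, the operators $H_{Y_{r,\ell}}$ and $H_{Z_\ell+W_\ell}$ agree. Thus, for fixed $r$, Lemma~\ref{l:stability} applies with constant $\delta$ and finite set $B_r$, and gives
\[
\lim_{\ell\to\infty}\|\chi_{I_E}(H_{Y_{r,\ell}})-\chi_{I_E}(H_{Y_{r,\infty}})\|=0.
\]
Since $\|Y_{r,\infty}-U\|_\infty\le c$, the same lemma with constant $c$ and finite set $F$ gives
\[
\lim_{r\to\infty}\|\chi_{I_E}(H_{Y_{r,\infty}})-\chi_{\{E\}}(H_U)\|=0.
\]
Take $Y_r=Y_{r,\ell(r)}$ with $\ell(r)\ge r$ sufficiently large, $F_r=B_{\ell(r)}$, and $P_{i,r}=\sum_{E\in S_i}\chi_{I_E}(H_{Y_r})$.
\end{proof}

\subsection{Pure Point Spectrum}
We now cover a compact interval of energies by gaps of finitely many operators, and place the corresponding potentials on successive shells. Avila introduced such a covering and concatenation argument to produce thin spectra for periodic operators on the line \cite{Avila}; see \cite{FGH} for a general formulation. Here it serves to move spectral weight onto isolated eigenvalues.

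\begin{proposition}\label{p:capture}
Let $U$ and $V$ be potentials, $F\subseteq X$ a finite set, and $\eps>0$. Let $P_1,\dots,P_n$ be discrete projections of $H_U$. There is a potential $\widetilde U$ such that:
\begin{enumerate}
\item[(i)] $\widetilde U=U$ on $F$, and $|\widetilde U-V|\le\max\{|U-V|,\eps\}+\eps$ pointwise;
\item[(ii)] $|\widetilde U-V|\le2\eps$ outside a finite set;
\item[(iii)] $H_{\widetilde U}$ has discrete projections $\widetilde P_1,\dots,\widetilde P_n$ and $Q$ with
\[
\|\widetilde P_i-P_i\|<\eps,\qquad\sum_{x\in F}\|(1-Q)\delta_x\|^2<\eps.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K$ be a compact interval containing $\spec H_Y$ for all $Y$ with $\|Y-V\|_\infty\le\|U-V\|_\infty+2\eps$. By gap-richness and compactness, there are compact intervals $K_1,\dots,K_m$ covering $K$ and potentials $V_1,\dots,V_m$ such that
\[
\|V_j-V\|_\infty\le\eps,\qquad K_j\cap\spec H_{V_j}=\emptyset.
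\]
Choose $0<\eta\le\eps/m$ smaller than every $\dist(K_j,\spec H_{V_j})$.

Starting from $U_0=U$, $P_i^{(0)}=P_i$, and $Q_0=0$, we construct potentials $U_j$ and discrete projections $P_i^{(j)}$ and $Q_j$ of $H_{U_j}$. The spectral weight not captured by $Q_j$ is the positive measure
\[
\nu_j(S)=\sum_{x\in F}\langle\delta_x,\chi_S(H_{U_j})(1-Q_j)\delta_x\rangle.
\]
We maintain the condition
\begin{equation}\label{eq:uncaptured}
\nu_j(K_1\cup\dots\cup K_j)<\eps,
\end{equation}
which holds trivially for $j=0$.

Given stage $j-1$, apply Lemma~\ref{l:splice} to the potentials $U_{j-1}$ and $V_j$ and the projections $P_i^{(j-1)}$ and $Q_{j-1}$. We obtain potentials $Y_r$ and discrete projections $P_{i,r}\to P_i^{(j-1)}$ and $Q_r'\to Q_{j-1}$. Let $\nu_r'$ be the measure defined as above from $Y_r$ and $Q_r'$. Since $H_{Y_r}\to H_{U_{j-1}}$ strongly, $\nu_r'\to\nu_{j-1}$ weakly. The set $K_1\cup\dots\cup K_{j-1}$ is closed, so for large $r$,
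\[
\nu_r'(K_1\cup\dots\cup K_{j-1})<\eps,\qquad\|P_{i,r}-P_i^{(j-1)}\|<\eps/m,\qquad F\subseteq B_r.
\]
Fix such an $r$, and put $U_j=Y_r$ and $P_i^{(j)}=P_{i,r}$.

Outside a finite set, $|U_j-V_j|\le\eta$. Hence $K_j\cap\ess H_{U_j}=\emptyset$, and $\chi_{K_j}(H_{U_j})$ is a discrete projection. Let $Q_j$ project onto the sum of its range and the range of $Q_r'$. Then $Q_j$ is discrete, $\nu_j\le\nu_r'$, and $\nu_j(K_j)=0$. This proves \eqref{eq:uncaptured}.

At each stage $U_j=U$ on $F$, and
\[
|U_j-V|\le\max\{|U_{j-1}-V|,\eps\}+\eta
\]
pointwise. Thus $\widetilde U=U_m$ satisfies (i). It satisfies (ii) because $|U_m-V_m|\le\eta$ outside a finite set. Finally, $\spec H_{\widetilde U}\subseteq K$ by (i), so \eqref{eq:uncaptured} gives $\nu_m(\R)<\eps$. This is (iii), with $\widetilde P_i=P_i^{(m)}$ and $Q=Q_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
As in \cite{AD}, we show that the essential spectrum generically carries no spectral weight. Let $\mathcal O_n$ be the set of $V$ for which $H_V$ has a discrete projection $Q$ with
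\[
\sum_{x\in B_n}\|(1-Q)\delta_x\|^2<1/n.
\]
This set is open by the norm continuity of Riesz projections. It is dense by Proposition~\ref{p:capture}, applied with $U=V$, $F=B_n$, and small $\eps$. For $V\in\bigcap_n\mathcal O_n$, the eigenvectors with eigenvalues outside $\ess H_V$ span a dense subspace. The spectral projection onto $\ess H_V$ is then zero. An open interval contained in the spectrum has a nonzero spectral projection, so $\ess H_V$ has empty interior. It is also compact and nonempty. Two claims remain.

\begin{claim}
If $H_V\psi=E\psi$, $\psi\in\ell^2(X)$, and $E\notin\ess H_V$, then $\psi$ satisfies \eqref{eq:decay}.
\end{claim}

\begin{claimproof}
This is the standard Combes--Thomas argument. By \eqref{eq:weyl}, there are a finite set $F$ and a constant $C$ such that
\[
\|u\|\le C\big(\|(H_V-E)u\|+\|1_Fu\|\big)\quad\text{for all }u\in\ell^2(X).
\]
Let $\omega(x)=e^{\alpha\min\{|x|,R\}}$ and $u=\omega\psi$. Then $(H_V-E)u=(J-\omega J\omega^{-1})u$. If $d$ is the maximal degree, then $\|J-\omega J\omega^{-1}\|\le d\|J\|(e^\alpha-1)$. For small $\alpha>0$, independent of $R$, we obtain $\|\omega\psi\|\le2C\|1_F\omega\psi\|$. Let $R\to\infty$.
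\end{claimproof}

\begin{claim}
For generic $V$, the set $\ess H_V$ has no isolated points.
\end{claim}

\begin{claimproof}
We follow \cite[Section~4]{AD}. For an open interval $I$ with rational endpoints, let $\mathcal N_I$ be the set of $V$ for which $I\cap\ess H_V$ consists of one point. It suffices to show that $\mathcal N_I$ is nowhere dense.

Let $V\in\mathcal N_I$, and call this point $E$. By Weyl's criterion, there are unit vectors $u_k$ with finite, pairwise disjoint supports such that $(H_V-E)u_k\to0$. Add a small constant $t>0$ to $V$ on the supports of the $u_{2k}$. The essential spectrum of the new operator contains the two points $E,E+t\in I$. The essential spectrum is $1$-Lipschitz in the potential for the Hausdorff metric, so a neighborhood of the new potential misses $\mathcal N_I$. Thus every open set that meets $\mathcal N_I$ contains a nonempty open set that misses it.
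\end{claimproof}

Intersecting the generic set in the last claim with $\bigcap_n\mathcal O_n$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:criterionwvn}]
Put $\eps_n=2^{-n}\eps/4$, $U_0=V$, and $F_0=\emptyset$. We construct potentials $U_n$ with $|U_n-V|\le2\eps_n$ outside a finite set, together with discrete projections $Q_1^{(n)},\dots,Q_n^{(n)}$ of $H_{U_n}$.

At stage $n\ge1$, choose a finite set
\[
F_n\supseteq F_{n-1}\cup B_n\cup\{x:|U_{n-1}(x)-V(x)|>2\eps_{n-1}\}.
\]
Apply Proposition~\ref{p:capture} to $U_{n-1}$, $V$, $F_n$, $\eps_n$, and the projections already constructed. This gives $U_n$ and projections satisfying
\begin{equation}\label{eq:cauchy}
\|Q_i^{(n)}-Q_i^{(n-1)}\|<\eps_n\quad(i<n),\qquad\sum_{x\in B_n}\|(1-Q_n^{(n)})\delta_x\|^2<\eps_n.
\end{equation}
Moreover, $U_n=U_{n-1}$ on $F_n$, and $|U_n-V|\le3\eps_{n-1}$ outside $F_n$.

The pointwise limit $U_\infty$ equals $V$ on $F_1$ and $U_n$ on $F_{n+1}$. Hence $W=U_\infty-V$ satisfies $|W|\le3\eps_{n-1}$ on $F_{n+1}\setminus F_n$. In particular, $W$ vanishes at infinity and $\|W\|_\infty\le3\eps_0<\eps$.

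By \eqref{eq:cauchy}, $Q_i^{(n)}$ converges in norm to an orthogonal projection $Q_i$ of finite rank. Since $H_{U_n}\to H_{V+W}$ strongly, $Q_i$ commutes with $H_{V+W}$, so its range is spanned by eigenvectors. For $x\in B_i$,
\[
\|(1-Q_i)\delta_x\|\le\sqrt{\eps_i}+\sum_{n>i}\eps_n.
\]
The right side tends to zero as $i\to\infty$. Every $\delta_x$ therefore lies in the closed span of the eigenvectors.
\end{proof}

\subsection{Stable Absolutely Continuous Spectrum}\label{ss:magneticproof}
For the magnetic operator, we show that the Weyl functions stay in a compact subset of the upper half-plane. This geometric way of detecting absolutely continuous spectrum is used for trees in \cite{FHS,KLW}.

\begin{proof}[Proof of Theorem~\ref{t:magnetic}]
Write $H=J_{\pi/2}+V$. For $x\in X$, let $X_x$ be the component containing $x$ after the edge $\{x,xa\}$ is deleted, and let $H^x$ be the restriction of $H$ to $\ell^2(X_x)$. For $\operatorname{Im}z>0$, put $g_x=\langle\delta_x,(H^x-z)^{-1}\delta_x\rangle$. Let $x_1=xb$ and $x_2=xb^{-1}$, and set
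\[
d_0=V(x)-z,\qquad d_j=V(x_j)-z-g_{x_ja}\quad(j=1,2).
\]
Taking the Schur complement onto the triangle $\{x,x_1,x_2\}$ gives
\begin{equation}\label{eq:triangle}
g_x=\frac{d_1d_2-1}{d_0d_1d_2-d_0-d_1-d_2}.
\end{equation}
The two cyclic terms of the determinant cancel because $i^3+(-i)^3=0$.

Let $\rho(g)=(g-i)/(g+i)$, and let $\Omega=\{g:|\rho(g)|\le1/2\}$, a compact disk in the upper half-plane. Regard the right side of \eqref{eq:triangle} as a function of $g_1=g_{x_1a}$ and $g_2=g_{x_2a}$. When $V=0$ and $z=0$, it equals $(g_1g_2-1)/(g_1+g_2)$, and
\[
\rho\Big(\frac{g_1g_2-1}{g_1+g_2}\Big)=\rho(g_1)\rho(g_2).
\]
It therefore maps $\Omega\times\Omega$ into $\{|\rho|\le1/4\}$. By continuity, there is $\eps_0>0$ such that it maps $\Omega\times\Omega$ into $\Omega$ whenever $\|V\|_\infty\le\eps_0$ and $|z|\le2\eps_0$.

Fix such $V$ and $z$ with $\operatorname{Im}z>0$. Truncate $H^x$ after $n$ generations of triangles, and add $-i$ to the potential at the two outer vertices of each triangle of the last generation. This starts the recursion \eqref{eq:triangle} at the value $i\in\Omega$, so the corresponding resolvent entry at $x$ lies in $\Omega$. The truncated operators, extended by zero, converge strongly to $H^x$. Their imaginary parts are nonpositive, so their resolvents at $z$ are bounded by $1/\operatorname{Im}z$ and also converge strongly. Hence $g_x\in\Omega$ for all $x$.

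Restoring the edge $\{x,xa\}$, we find that
\[
\langle\delta_x,(H-z)^{-1}\delta_x\rangle=-\frac1{g_{xa}-g_x^{-1}}
\]
lies in a compact subset of the upper half-plane that does not depend on $x$ or $z$. By Stieltjes inversion, the spectral measure of every $\delta_x$ is absolutely continuous on $(-\eps_0,\eps_0)$, with density bounded above and below by positive constants.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASW} M.~Aizenman, R.~Sims, and S.~Warzel.
Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs.
\emph{Probab. Theory Related Fields}, 136:363--394, 2006.

\bibitem{AW} M.~Aizenman and S.~Warzel.
Resonant delocalization for random Schr\"odinger operators on tree graphs.
\emph{J. Eur. Math. Soc.}, 15:1167--1222, 2013.

\bibitem{Avila} A.~Avila.
On the spectrum and Lyapunov exponent of limit periodic Schr\"odinger operators.
\emph{Comm. Math. Phys.}, 288:907--918, 2009.

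\bibitem{AD} A.~Avila and D.~Damanik.
Pure point spectrum is generic.
arXiv:2606.12121, 2026.

\bibitem{Borell} C.~Borell.
Convex set functions in $d$-space.
\emph{Period. Math. Hungar.}, 6:111--136, 1975.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb.
On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation.
\emph{J. Funct. Anal.}, 22:366--389, 1976.

\bibitem{Denisov} S.~A. Denisov.
On the preservation of absolutely continuous spectrum for Schr\"odinger operators.
\emph{J. Funct. Anal.}, 231:143--156, 2006.

\bibitem{FGH} J.~Fillman, M.~N. Gradner, and H.~J. Hendricks.
Thin spectra for periodic and ergodic word models.
arXiv preprint, 2025.

\bibitem{FHS} R.~Froese, D.~Hasler, and W.~Spitzer.
Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem.
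\emph{Comm. Math. Phys.}, 269:239--257, 2007.

\bibitem{Gardner} R.~J. Gardner.
The Brunn--Minkowski inequality.
\emph{Bull. Amer. Math. Soc.}, 39:355--405, 2002.

\bibitem{JL} V.~Jak\v si\'c and Y.~Last.
Extended states on the Bethe lattice revisited.
arXiv:2610.11611, 2026.

\bibitem{KLW} M.~Keller, D.~Lenz, and S.~Warzel.
On the spectral theory of trees with finite cone type.
\emph{Israel J. Math.}, 194:107--135, 2013.

\bibitem{Klein} A.~Klein.
Extended states in the Anderson model on the Bethe lattice.
\emph{Adv. Math.}, 133:163--184, 1998.

\bibitem{Simon} B.~Simon.
Operators with singular continuous spectrum: I. General operators.
\emph{Ann. of Math.}, 141:131--145, 1995.

\bibitem{VH} E.~Vock and W.~Hunziker.
Stability of Schr\"odinger eigenvalue problems.
\emph{Comm. Math. Phys.}, 83:281--302, 1982.

\end{thebibliography}

\end{document}
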